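\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}

\title{Optimal Low-Treewidth Pattern Covering in $H$-Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Marx, Pilipczuk, and Pilipczuk showed how to sample an induced subgraph of an
$H$-minor-free graph, with a tree decomposition of width $\Ot(k)$, so that with
probability $2^{-\Ot(\sqrt k)}n^{-O(1)}$ an unknown $k$-vertex pattern lies in the
subgraph and has $\Ot(\sqrt k)$ vertices in each bag. We prove two optimal forms of
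this theorem. In a $K_h$-minor-free graph, width $O(h^2k)$ and $O(h\sqrt k)$ pattern
vertices per bag can be achieved with probability $1/2$. With probability
$2^{-O(h\sqrt k)}$, the pattern can be covered by a subgraph whose \emph{treewidth}
is $O(h\sqrt k)$. The pattern may be disconnected, the bounds are tight in both $h$
and $k$, and both constructions can be made deterministic.

We also cover the distance-$d$ neighborhood of the pattern in every apex-minor-free
class, with the optimal treewidth $O(d\sqrt k)$, and we give a version for exact
counting. As a consequence, \textsc{Directed $k$-Path} can be solved
deterministically in time $2^{O(\sqrt k)}n^{O(1)}$ on $H$-minor-free graphs.
\end{abstract}

\section{Introduction}

Many problems that ask for a solution of size $k$ in a planar or $H$-minor-free graph
can be solved in time $2^{O(\sqrt k)}n^{O(1)}$ by bidimensionality~\cite{DFHT}. That
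method needs large treewidth to decide the instance, which it does not do once the
input has directions or weights. Baker's layering~\cite{Baker} has no such
restriction, but it reduces the treewidth only to $O(k)$.

Fomin et al.~\cite{FLMPPS} introduced \emph{low-treewidth pattern covering} to close
this gap. In a graph that excludes an apex graph as a minor, they sample a set $A$
with $\tw(G[A])=O(\sqrt k\log k)$ that contains a given \emph{connected} $k$-vertex
pattern with probability $2^{-O(\sqrt k\log^2k)}n^{-O(1)}$. They asked whether this
can be derandomized, and whether it extends to disconnected patterns and to all
excluded minors. For planar graphs, Nederlof~\cite{Ned} gave deterministic algorithms
that detect and count possibly disconnected patterns, and Bentert, Fomin, and
Golovach~\cite{BFG} extended his approach to weighted problems. Their algorithms use
large separators that contain few pattern vertices. The strongest result we know for
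$H$-minor-free graphs is of the same kind.

\begin{theorem}[Marx, Pilipczuk, and Pilipczuk~\cite{MPP}]\label{thm:old}
Fix $H$. Given an $H$-minor-free graph $G$ and $k\ge2$, one can sample in polynomial
time an induced subgraph $G'$ and a tree decomposition of $G'$ of width
$O_H(k\log k)$ with the following property. For each set $Z$ of at most $k$ vertices,
with probability at least $2^{-O_H(\sqrt k\log^2k)}n^{-O_H(1)}$, the set $Z$ lies in
$G'$ and has $O_H(\sqrt k\log^2k)$ vertices in each bag.
\end{theorem}

For $K_{3,h}$-minor-free graphs and fixed $d$, they also prove this for the
neighborhood $N^d[Z]$, with $O_{d,h}(\sqrt k\log^6k)$ of its vertices per bag. They
leave open the extension to apex-minor-free graphs, as well as counting.

\paragraph{Our results.}
Our first theorem removes the logarithms from the two size bounds of
Theorem~\ref{thm:old} and raises the success probability to a constant. Throughout,
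$h\ge3$, and the constants in $O(\cdot)$ are absolute unless there is a subscript. An
$H$-minor-free graph is $K_h$-minor-free for every $h\ge|V(H)|$.

\begin{theorem}\label{thm:sparse}
Given a $K_h$-minor-free graph $G$ and an integer $k\ge1$, one can compute in
deterministic time $2^{O(h)}n^{O(1)}$ a list of $O(k\log n)$ induced subgraphs of
$G$, each with a tree decomposition of width $O(h^2k)$, such that the following
holds. For each set $Z$ of at most $k$ vertices, at least half of the subgraphs
contain $Z$ and have $O(h\sqrt k)$ vertices of $Z$ in every bag.
\end{theorem}

The second theorem bounds the treewidth itself, so any algorithm for graphs of small
treewidth can be applied without modification. It gives the whole trade-off between
treewidth and probability, and answers the three questions of Fomin et al.

\begin{theorem}\label{thm:cover}
Given a $K_h$-minor-free graph $G$ and integers $k\ge 1$ and $1\le s\le h\sqrt k$,
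one can compute in deterministic time $2^{O(h+s)}n^{O(1)}$ a list of
$2^{O(s)}k\log n$ sets $A\subseteq V(G)$, each with a tree decomposition of $G[A]$ of
width $O(h^2k/s)$, such that each set of at most $k$ vertices is contained in at
least a $2^{-O(s)}$ fraction of them. A uniformly random member of the list can be
sampled in time $2^{O(h)}n^{O(1)}$.
\end{theorem}

For $s=\lfloor h\sqrt k\rfloor$ the treewidth is $O(h\sqrt k)$ and the probability is
$2^{-O(h\sqrt k)}$, with no dependence on $n$. The distance version is as follows.

\begin{theorem}\label{thm:dist}
Fix an apex graph $H$. Given an $H$-minor-free graph $G$ and integers $d,k\ge1$ and
$1\le s\le\sqrt k$, one can compute in deterministic time $2^{O(s)}n^{O_H(1)}$ a list
of $2^{O(s)}k\log n$ sets $A\subseteq V(G)$ with $\tw(G[N^d[A]])=O_H(dk/s)$, such
that each set of at most $k$ vertices is contained in at least a $2^{-O(s)}$ fraction
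of them. A uniformly random member can be sampled in polynomial time.
\end{theorem}

Tree decompositions of this order of width can be found in polynomial
time~\cite{FHL}. Excluding an apex graph is necessary. As observed in~\cite{MPP}, a
single universal vertex added to a large grid has the whole graph as its
neighborhood.

For counting, every pattern has to contribute exactly once. We write $[\mathsf P]$
for $1$ if the statement $\mathsf P$ holds and $0$ otherwise.

\begin{theorem}\label{thm:count}
Fix $H$, and let $d=0$, or let $d\geq1$ and $H$ be an apex graph. Given an
$H$-minor-free graph $G$ and $k\geq1$, one can compute in deterministic time
$2^{O(\sqrt k)}n^{O_H(1)}$ a list of tuples $(A_j,\varepsilon_j,w_j,T_j)$ with
$A_j\subseteq V(G)$, $\varepsilon_j\in\mathbb Z$,
$w_j\colon V(G)\to\mathbb Z_{\ge0}$ and $T_j\subseteq\mathbb Z_{\ge0}$. All these
integers have absolute value at most $2^{O(\sqrt k)}n^{O(1)}$, we have
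$\tw(G[N^d[A_j]])=O_H((d+1)\sqrt k)$, and each set $Z$ of at most $k$ vertices
satisfies
\[ \sum_j\varepsilon_j\cdot\Big[Z\subseteq A_j\text{ and }
   \sum_{z\in Z}w_j(z)\in T_j\Big]=1 . \]
\end{theorem}

Section~\ref{sec:lower} shows that, for $h\ge5$ and $k\ge h^2$, the width and the
number of pattern vertices in Theorem~\ref{thm:sparse} and the trade-off in
Theorem~\ref{thm:cover} are optimal up to absolute constants. The trade-off in
Theorem~\ref{thm:dist} is optimal in $d$, $k$ and $s$. We also show that not even
Theorem~\ref{thm:old} extends to all hereditary classes with separators of size
$O(\sqrt n)$. These lower bounds concern decompositions, not running times. We do not
know whether the factor $\log n$ in the lengths of the lists is needed, and we do not
optimize the dependence on $H$ in Theorem~\ref{thm:dist}.

\subsection{Algorithmic applications}

Each algorithm below runs a known dynamic program on every member of a list. All of
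them are deterministic, and $H$ is fixed.

\paragraph{Directed paths.}
A directed $k$-vertex path of minimum weight can be found in time $2^{O(t)}n^{O(1)}$
on graphs of treewidth $t$ by the rank-based approach~\cite{BCKN}. By
Theorem~\ref{thm:cover}, time $2^{O(\sqrt k)}n^{O(1)}$ suffices when the underlying
graph is $H$-minor-free. The earlier algorithms have a polylogarithmic factor in the
exponent, even on planar graphs, and those for non-planar classes are randomized.

\paragraph{Disconnected patterns and neighborhoods.}
The same running time follows for the weighted versions of \textsc{Densest
$k$-Subgraph} and \textsc{$k$-Independent Set}. On apex-minor-free graphs,
Theorem~\ref{thm:dist} gives it for finding $k$ vertices whose distance-$d$
neighborhood has maximum weight, for fixed $d$.

\paragraph{Counting.}
A dynamic program can record the sum of $w_j$ over a partial solution. Hence
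Theorem~\ref{thm:count} counts the independent sets of size $k$, or the matchings of
size $k$, of an $H$-minor-free graph in time $2^{O(\sqrt k)}n^{O(1)}$.

\section{Overview}

This section is informal. The proofs use neither the structure theorem for excluded
minors nor the duality between paths and separators behind~\cite{FLMPPS,Ned,MPP}, and
those of Theorems~\ref{thm:sparse} and~\ref{thm:cover} are self-contained.

\subsection{One coloring for all patterns}

We construct a random tree decomposition of the whole graph and a coloring $\chi$ by
positive integers, such that the vertices in a bag have distinct colors and
\[ \Pr[\chi(v)>m]=O(h^2/m)\qquad\text{for all $v$ and $m$.} \]
Keeping the first $m$ colors gives fractional treewidth-fragility in the sense of
Dvo\v r\'ak~\cite{Dvo}; see also the colorings of DeVos et al.~\cite{DeVos}. What
matters here is that a single tree decomposition serves all values of $m$.

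Let $h$ be constant. A $k$-vertex pattern is likely to avoid the colors above $O(k)$,
and to have only $O(\sqrt k)$ vertices of color above $\sqrt k$. This is
Theorem~\ref{thm:sparse}. For Theorem~\ref{thm:cover} we keep the first $\sqrt k$
colors and guess which other colors occur on the pattern. A color close to
$2^j\sqrt k$ can be described with $O(j)$ bits on average, and the pattern has about
$\sqrt k/2^j$ such colors. The guess therefore takes $O(\sqrt k)$ bits. A similar
accounting over scales appears in the sparsity-sensitive patching of~\cite{KNW}.

\subsection{The counter process}

The only property of $G$ that we need is a separator theorem with vertex costs $c$:
some balanced separator costs $O(h)\|c\|_2$ (Section~\ref{sec:sep}). Give each vertex
a counter. Compute $n$ balanced separators in turn, using the counters as costs, and
increase the counters on each separator found. Then choose one of the $n$ separators
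at random, freeze its vertices at the values they had when it was computed, and
recurse on the components. A vertex frozen at value $j$ will get a color of order
$n/j$.

If every recursive call began with fresh counters, a vertex would run the risk of a
large color at every level of the recursion. We instead pass the counters on. A vertex
then has only \emph{one} chance, of probability $1/n$, to be frozen at any given
value $j<n$. The inherited counters make later separators more expensive, and we
control this by balancing with respect to their squares
(Section~\ref{sec:counter}).

\subsection{Extending to $d\ge1$}

We cover the balls of radius $d+1$ by clusters of diameter $O(d)$, and show that the
intersection graph of the clusters again has cheap separators. We color that graph.
When an apex graph is excluded, replacing the clusters by their vertices multiplies
the treewidth by only $O(d)$.

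\section{Preliminaries}

The input graph $G$ has $n\geq2$ vertices, and we assume $k\le n$. We write
$[m]=\{1,\dots,m\}$, and logarithms are binary. The open neighborhood of $U$ is
$N(U)$, and $N^d[U]$ is the set of vertices at distance at most $d$ from $U$. For a
real function $f$ on vertices, $f(A)=\sum_{v\in A}f(v)$ and $\|f\|$ is the Euclidean
norm. An \emph{apex graph} is a graph that becomes planar after deleting one vertex.

Given nonnegative vertex weights $\mu$, a set $S$ is a \emph{balanced separator} if
every component of $G-S$ has at most half of the total weight. We use two standard
facts. Every tree decomposition has a bag that is a balanced separator. If connected
vertex sets pairwise intersect, then some bag meets all of them; this follows from
the Helly property of subtrees of a tree.

\begin{definition}
Let $\alpha\ge1$. A graph is \emph{$\alpha$-separable} if each of its induced
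subgraphs, with any nonnegative rational weights $\mu$ and positive rational costs
$c$ on its vertices, has a balanced separator $S$ with $c(S)\le\alpha\|c\|$. A
\emph{separator routine} is an algorithm that finds such a set.
\end{definition}

\begin{definition}
A \emph{rainbow decomposition} of $G$ is a tree decomposition of $G$ together with a
coloring $\chi\colon V(G)\to\{1,2,\dots\}$ that is injective on every bag. A list of
colorings $\chi_1,\dots,\chi_L$ is \emph{$\kappa$-light} if, for every vertex $v$ and
every $m\geq1$,
\[ |\{i\in[L]:\chi_i(v)>m\}|\le \kappa L/m+2\log n . \]
\end{definition}

For a set $I$ of colors, a rainbow decomposition restricts to a tree decomposition of
$G[\chi^{-1}(I)]$ whose bags have size at most $|I|$.

\subsection{Tools for the distance version}

The following results are used only for $d\ge1$. The algorithms in the first two are
deterministic, and all three can be applied to each component separately.

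\begin{theorem}[Sparse covers~\cite{AGMW}]\label{thm:agmw}
For every $h$ there is $b=b(h)\geq1$ with the following property. Given a
$K_h$-minor-free graph with positive edge lengths and $\rho>0$, one can compute in
polynomial time a family of vertex sets such that each set induces a connected
subgraph of diameter at most $b\rho$, each ball of radius $\rho$ is contained in some
set, and each vertex belongs to at most $b$ sets.
\end{theorem}

\begin{theorem}[Shortcut partitions~\cite{CCLMST}]\label{thm:shortcut}
For every $h$ there is $\rho=\rho(h)\geq1$ with the following property. Given a
$K_h$-minor-free graph and $\Delta\ge1$, one can partition its vertices in polynomial
time into sets inducing connected subgraphs of diameter at most $\Delta$, so that
vertices at distance at most $\Delta$ are at distance at most $\rho$ once each set is
contracted.
\end{theorem}

Let $Q_w$ be the $w\times w$ grid with a diagonal added to every cell, all in the
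same direction, and with one corner of degree two then joined to all boundary
vertices.

\begin{theorem}[\cite{FGT}]\label{thm:fgt}
For every apex graph $H$ there is $c_H$ such that every connected $H$-minor-free
graph of treewidth at least $c_Hw$ can be contracted to $Q_w$.
\end{theorem}

\section{Separators with vertex costs}\label{sec:sep}

\begin{theorem}\label{thm:sep}
Every $K_h$-minor-free graph is $55h$-separable, with a separator routine that runs
in time $2^{O(h)}n^{O(1)}$.
\end{theorem}

For planar graphs such a theorem is due to Djidjev~\cite{Dji}. For unit costs and
weights, the bound $O(h\sqrt n)$ was recently proved by Conroy, Le, and
Spalding-Jamieson~\cite{CLS}, building on~\cite{AST,PRS,Le}. We adapt their proof.
The three cases below are theirs, and Claim~\ref{cl:walk} is their hitting-walk
argument in dual form. Our changes are the costs, the weights, and an algorithm that
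examines only explicitly listed cuts.

Normalize so that $\mu(V(G))=1$ and $\|c\|=1$, and put
$\vol(A)=\sum_{v\in A}c(v)^2$. Call $A$ \emph{big} if $\mu(A)>1/2$ and $\vol(A)>1/2$.
Any two big sets intersect.

\begin{lemma}\label{lem:phase}
In time $2^{O(h)}n^{O(1)}$ one can find a set $S$ with $c(S)\le16h$ such that no
component of $G-S$ is big.
\end{lemma}

\begin{proof}
If $G$ has no big component, take $S=\emptyset$. Otherwise we maintain a big
connected set $C$, a set $R$, and disjoint, connected, pairwise adjacent sets
$B_1,\dots,B_q$, all disjoint from $C$, such that
\begin{equation}\label{eq:inv}
 N(C)\subseteq R\cup B_1\cup\dots\cup B_q,\qquad
 c(R)\le h\vol(V(G)\setminus C),\qquad c(N(C)\cap B_i)\le15 .
\end{equation}
Initially $C$ is the big component, $R=\emptyset$ and $q=0$.

\paragraph{One iteration.}
Discard the sets $B_i$ that are not adjacent to $C$. The remaining ones form a clique
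minor with $C$, so $q\le h-2$. Let $A_i=C\cap N(B_i)$. For $Y\subseteq C$, let $C_Y$
be the big component of $G[C]-Y$, or $\emptyset$ if there is none. We will find a set
$Y\subseteq C$ of one of three types:
\begin{enumerate}
\item[(a)] $Y\ne\emptyset$ and $c(Y)\le h\vol(C\setminus C_Y)$;
\item[(b)] $c(Y)\le1$ and $C_Y\cap A_i=\emptyset$ for some $i$;
\item[(c)] $c(Y)\le15$, and $Y$ is nonempty, connected, and meets every $A_i$.
\end{enumerate}
If $C_Y=\emptyset$, return $S=N(C)\cup Y$. Each component of $G-S$ is disjoint from
$C$ or is a component of $G[C]-Y$, so none is big. By~\eqref{eq:inv},
$c(S)\le h+15(h-1)\le16h$.

Suppose that $C_Y\ne\emptyset$. For type (a), add $Y$ to $R$ and replace $C$ by
$C_Y$. For type (c), put $B_{q+1}=Y$ and replace $C$ by $C_Y$. For type (b), move
from $C$ to $B_i$ all components of $G[C\setminus C_Y]$ that meet $A_i$. The rest of
$C$ contains $C_Y$ and is connected, since every component of $G[C\setminus C_Y]$ is
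adjacent to $C_Y$. It avoids $A_i$, so its neighbors in the enlarged $B_i$ are
adjacent to $C_Y$ and lie in $Y$. In all three cases \eqref{eq:inv} is preserved and
$C$ shrinks. Hence there are at most $n$ iterations.

\paragraph{Level sets.}
It remains to find $Y$. A vertex of $C$ with cost at least $1/h$ forms a set of type
(a), so assume that $c<1/h$ on $C$. If $q=0$, any vertex forms a set of type (c), so
assume $q\geq1$.

Give each edge $uv$ of $G[C]$ the length $(c(u)+c(v))/2$. For a function $f$ on $C$
that is $1$-Lipschitz for these lengths, define the \emph{level sets}
\[ Y(f,\theta)=\{v\in C:|f(v)-\theta|\le c(v)/2\}. \]
There are $O(n)$ distinct ones. Each component of $G[C]-Y(f,\theta)$ lies in
$\{f<\theta\}$ or in $\{f>\theta\}$. We use the inner product
$\langle f,g\rangle=\sum_{v\in C}c(v)^2f(v)g(v)$ and write $\|f\|_*$ for its norm.

\begin{claim}\label{cl:conc}
If no level set of $f$ has type (a), then $\|f-m\|_*\le3/h$ for some real $m$.
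\end{claim}

\begin{proof}[Proof of the claim]
Let $m$ be a value of $f$ such that $\{f>m\}$ and $\{f<m\}$ both have volume at most
$1/2$. Let $\theta>m$ and $Y=Y(f,\theta)$. Then $C_Y\subseteq\{f<\theta\}$. If
$\{f\ge\theta\}$ is nonempty, then so is $Y$, because $C$ is connected. As $Y$ is not
of type (a), we get $c(Y)\ge h\vol\{f\ge\theta\}$. Symmetrically,
$c(Y(f,\theta))\ge h\vol\{f\le\theta\}$ for $\theta<m$. Multiplying by $|\theta-m|$
and integrating gives
\[ \frac h2\|f-m\|_*^2\le\int|\theta-m|\,c(Y(f,\theta))\,d\theta
 \le\sum_{v\in C}c(v)^2\Big(|f(v)-m|+\frac{c(v)}2\Big)\le\|f-m\|_*+\frac1{2h}. \]
Hence $h\|f-m\|_*\le1+\sqrt2<3$.
\end{proof}

Let $g_i$ be the distance from $A_i$ in $G[C]$, and let $X_i=\{g_i\le2/h\}$. Suppose
that $\vol(X_i)<1/h$. For $\theta\in[0,1/h]$ the sets $Y(g_i,\theta)$ lie in $X_i$,
and their average cost is at most $h\vol(X_i)<1$. The set $\{g_i<\theta\}\subseteq
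X_i$ is not big, so the cheapest of these level sets has type (b). We may therefore
assume that $\vol(X_i)\ge1/h$ for all $i$.

\paragraph{A short walk.}
For nonempty $J\subseteq[q]$, let $f_J(v)$ be the least length of a walk in $G[C]$
that ends at $v$ and visits $X_i$ for every $i\in J$. These functions are
$1$-Lipschitz, and a shortest-path computation on $C\times2^{[q]}$ finds them all. If
one of their level sets has type (a), we are done. Assume that none does.

\begin{claim}\label{cl:walk}
Some walk of length at most $12$ visits all of $X_1,\dots,X_q$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\varphi_i=\mathbf 1_{X_i}/\vol(X_i)$, so that $\langle1,\varphi_i\rangle=1$ and
$\|\varphi_i\|_*^2\le h$. Let $a_t$ be the average of $\langle f_J,\varphi_i\rangle$
over all $J$ of size $t$ and all $i\in J$. Then $a_1=0$, and it suffices to show that
$a_q\le12$.

Fix $1\le t<q$ and let $J$ be a uniformly random set of size $t$. Put
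$\epsilon_i=-1/t$ for $i\in J$ and $\epsilon_i=1/(q-t)$ otherwise, and let
$\varphi=\sum_i\epsilon_i\varphi_i$. The functions $f_{J\cup\{i\}}$ and $f_J$ agree
on $X_i$, so $a_{t+1}-a_t=\E\langle f_J,\varphi\rangle$. We have
$\E\epsilon_i^2=1/(t(q-t))$. Since $\sum_i\epsilon_i=0$, symmetry gives
$\E\epsilon_i\epsilon_j\le0$ for $i\ne j$. As
$\langle\varphi_i,\varphi_j\rangle\ge0$, it follows that
$\E\|\varphi\|_*^2\le h^2/(t(q-t))$. Now $\langle1,\varphi\rangle=0$, so
Claim~\ref{cl:conc} and the Cauchy--Schwarz inequality give
$a_{t+1}-a_t\le3/\sqrt{t(q-t)}$. Finally,
\[ \sum_{t=1}^{q-1}\frac1{\sqrt{t(q-t)}}\le2\sum_{1\le t\le q/2}\sqrt{\frac2{qt}}\le4 .
   \qedhere \]
\end{proof}

Join this walk to each $A_i$ by a path of length at most $2/h$. The vertices of a
walk of length $\ell$ cost at most $\ell+1/h$ in total. We thus obtain a connected
set of cost at most $12+1/h+3q/h\le15$, which has type (c).
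\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
While some component has more than half of the original weight, apply
Lemma~\ref{lem:phase} to it, after renormalizing, and delete the resulting set. The
volume of this component at least halves each time. There are at most $n$ steps, and
the total cost is at most $16h\|c\|\sum_{j\ge0}2^{-j/2}\le55h\|c\|$.
\end{proof}

\section{The counter process}\label{sec:counter}

This section proves our main technical result.

\begin{theorem}\label{thm:rainbow}
Given an $\alpha$-separable graph $G$ and an integer $L\geq1$, one can compute $L$
rainbow decompositions of $G$ whose colorings form a $1000\alpha^2$-light list. The
algorithm is deterministic, makes at most $Ln^2$ calls to a separator routine, and
otherwise runs in time polynomial in $n$ and $L$.
\end{theorem}

We first construct one decomposition. In place of the random choices in the overview,
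we minimize a given penalty. Controlling the boundary of a recursive call by a
balanced separator is the classical method of~\cite{RS}.

\begin{lemma}\label{lem:counter}
Let $G$ be $\alpha$-separable, and let $\pi\colon V(G)\times[n]\to\mathbb Q_{\ge0}$
satisfy $\pi(v,n)=0$ for all $v$. In polynomial time and with at most $n^2$ calls to
a separator routine, one can compute a tree decomposition of $G$ and a function
$y\colon V(G)\to[n]$ such that $y(B)\le117\alpha^2n$ for every bag $B$, and
\[ \sum_v\pi(v,y(v))\le\frac1n\sum_v\sum_{j=1}^{n}\pi(v,j). \]
\end{lemma}

\begin{proof}
Put $\sigma=13\alpha^2n$.

\paragraph{The recursive procedure.}
A call receives a nonempty set $U$ and counters $x_1\colon U\to[n]$. At that time $y$
is already defined on $W=N(U)$, and is undefined on $U$. The call gives the weight
$\mu(v)=x_1(v)^2$ to each $v\in U$, and the weight $\mu(v)=n\,y(v)$ to each $v\in W$.
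We maintain the invariant
\begin{equation}\label{eq:pot}
 \mu(U\cup W)\le8n\sigma .
\end{equation}
The initial call has $U=V(G)$ and $x_1\equiv1$, and satisfies~\eqref{eq:pot}.

The call fixes a vertex $u_0\in U$ and performs $n$ rounds. In round $i$, let the
cost $c_i$ equal $x_i$ on $U$ and $y$ on $W$. Find a separator of $G[U\cup W]$ that
is balanced for $\mu$ and has cost at most $\alpha\|c_i\|$, and let $S_i$ be this
separator together with $u_0$. Set
\[ x_{i+1}(v)=\begin{cases}\min(n,x_i(v)+1)&\text{if }v\in S_i\cap U,\\
   x_i(v)&\text{if }v\in U\setminus S_i.\end{cases} \]
After the last round, select the index $i\in[n]$ that minimizes
$\sum_{v\in S_i\cap U}\pi(v,x_i(v))$. Define $y(v)=x_i(v)$ for $v\in S_i\cap U$, and
create the bag $W\cup S_i$. For each component $D$ of $G[U\setminus S_i]$, make a
child call on $D$ with the \emph{last} counters $x_{n+1}|_D$. Note that
$N(D)\subseteq W\cup S_i$, so $y$ is defined on $N(D)$.

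Every call defines $y$ at a new vertex, so there are at most $n$ calls. The bags,
arranged on the recursion tree, form a tree decomposition. Indeed, a vertex of a bag
either receives its value in that call or belongs to the parent bag. An edge lies in
the bag of the call in which the later of its ends receives its value.

\paragraph{Analysis: the weight of a bag.}
\begin{claim}\label{cl:round}
In a call satisfying~\eqref{eq:pot}, every round $i$ has $c_i(S_i)\le\sigma$ and
increases the sum of the squared counters by at most $3\sigma$.
\end{claim}

\begin{proof}[Proof of the claim]
Since $y\le n$, we have $\|c_1\|^2\le\mu(U\cup W)\le8n\sigma$. By induction on $i$,
we get $\|c_i\|^2\le11n\sigma<(12\alpha n)^2$. Hence
$c_i(S_i)\le12\alpha^2n+n\le\sigma$. Raising a counter $x\geq1$ by one increases its
square by at most $3x$, so the total increase is at most $3c_i(S_i)$.
\end{proof}

Let $i$ be the selected index. Then $y(S_i)=c_i(S_i)\le\sigma$, and
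$y(W)\le8\sigma$ by~\eqref{eq:pot}. So the bag has $y(W\cup S_i)\le
9\sigma=117\alpha^2n$.

Consider a child call on $D$. Let $D^+$ be the component of $G[U\cup W]-S_i$ that
contains $D$. Then $N(D)\subseteq(W\cap D^+)\cup S_i$ and $\mu(D^+)\le4n\sigma$. By
Claim~\ref{cl:round}, the total weight in the child call is
\[ \sum_{v\in D}x_{n+1}(v)^2+n\,y(N(D))\le\mu(D^+)+3n\sigma+n\,y(S_i)\le8n\sigma . \]
Thus \eqref{eq:pot} is maintained.

\paragraph{Analysis: the penalty.}
Say that round $i$ of a call \emph{charges} the pair $(v,j)$ if $v\in S_i\cap U$ and
$x_i(v)=j$, whether or not $i$ is selected. The calls with $v\in U$ form a path in
the recursion tree. Along this path the counter of $v$ never decreases, and a round
that charges $(v,j)$ with $j<n$ raises it to $j+1$. Hence each pair $(v,j)$ with
$j<n$ is charged at most once in the entire run.

The penalty of the selected round is at most the average over the $n$ rounds of its
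call. Summing over all calls and using $\pi(v,n)=0$ gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rainbow}]
We apply Lemma~\ref{lem:counter} $L$ times, obtaining $y_1,\dots,y_L$. The penalties
are chosen by the multiplicative weights method (see~\cite{AHK}). For $v\in V(G)$ and
$j\in[n-1]$, let
\[ a_\ell(v,j)=|\{i\le\ell:y_i(v)\le j\}|,\qquad
   \Psi_\ell=\sum_{v,j}2^{a_\ell(v,j)}(1+j/n)^{-\ell}. \]
In application $\ell+1$, put $w(v,j)=2^{a_\ell(v,j)}(1+j/n)^{-\ell-1}$ and
$\pi(v,j')=\sum_{j'\le j<n}w(v,j)$. Then
\[ \Psi_{\ell+1}=\sum_{v,j}w(v,j)+\sum_v\pi(v,y_{\ell+1}(v))
   \le\sum_{v,j}w(v,j)(1+j/n)=\Psi_\ell . \]
Hence $\Psi_L\le\Psi_0\le n^2$. Looking at a single term of $\Psi_L$, we obtain
\begin{equation}\label{eq:tail}
 |\{i\in[L]:y_i(v)\le j\}|\le2Lj/n+2\log n .
\end{equation}
This also holds, trivially, for $j=0$ and for $j\ge n$.

It remains to turn each $y_i$ into a coloring. Let $K=\lceil117\alpha^2\rceil$. The
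\emph{level} of $v$ is the integer $r\geq0$ with $2^{-r-1}<y_i(v)/n\le2^{-r}$. Each
bag has fewer than $K2^{r+1}$ vertices of level $r$. We color them with the integers
in $(K2^{r+1},K2^{r+2}]$, greedily, in order of the depth of their topmost bags. When
$v$ is colored, all earlier vertices that share a bag with $v$ lie in the topmost bag
of $v$, so a color is available. The resulting coloring $\chi_i$ is injective on
every bag and satisfies $\chi_i(v)\le4Kn/y_i(v)$.

If $\chi_i(v)>m$, then $y_i(v)\le\lfloor4Kn/m\rfloor$. By~\eqref{eq:tail}, the list
is $8K$-light, and $8K\le1000\alpha^2$.
\end{proof}

\section{The algorithms}

\subsection{Pattern-sparse decompositions}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
By Theorems~\ref{thm:sep} and~\ref{thm:rainbow}, we can compute
$L=\lceil16k\log n\rceil$ rainbow decompositions that form a $\kappa$-light list,
where $\kappa=1000(55h)^2$. Restrict each of them to the vertices of color at most
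$8\kappa k$. The width is then $O(h^2k)$.

Each vertex is deleted for at most a $1/(4k)$ fraction of the indices. So $Z$ is kept
in full for at least three quarters of them. Let $t=\lceil\sqrt{\kappa k}\rceil$. The
average number of vertices of $Z$ with color above $t$ is at most
$\kappa k/t+1/8\le2t$. By Markov's inequality, this number is at most $8t$ for at
least three quarters of the indices. A bag has at most $t$ vertices of color at most
$t$. Hence, for at least half of the indices, $Z$ is kept and every bag has at most
$9t=O(h\sqrt k)$ of its vertices.
\end{proof}

\subsection{Covering by subgraphs of small treewidth}\label{sec:price}

Let $\chi_1,\dots,\chi_L$ be any $\kappa$-light list with $L\ge14k\log n$, and let
$s$ be an integer with $1\le s\le\sqrt{\kappa k}$. Group the colors into blocks of
$g=\lceil\kappa k/s^2\rceil\le2\kappa k/s^2$ consecutive integers. The block of $v$
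in the $i$th coloring is $\psi_i(v)=\lceil\chi_i(v)/g\rceil$.

The \emph{price} $\omega(a)$ of block $a$ is the number of integers $j\ge0$ with
$a>2^js$. Thus the first $s$ blocks are free, and exactly $2^{j-1}s$ blocks have
price $j\ge1$. Define
\begin{align*}
 \cI&=\{I\subseteq\{s+1,s+2,\dots\}:\textstyle\sum_{a\in I}\omega(a)\le6s\},&
 A_{i,I}&=\psi_i^{-1}([s]\cup I),\\
 I_i(Z)&=\{\psi_i(z):z\in Z\}\setminus[s],&
 p_i(v)&=\min(\omega(\psi_i(v)),6s+1).
\end{align*}
Note that $Z\subseteq A_{i,I}$ if and only if $I_i(Z)\subseteq I$.

\begin{lemma}\label{lem:price}
\begin{enumerate}
\item[(i)] $|\cI|\le2^{13s}$, and for $I\in\cI$ the coloring $\chi_i$ uses at most
$14\kappa k/s$ colors on $A_{i,I}$.
\item[(ii)] If $|Z|\le k$, then $\sum_{i}p_i(Z)\le3sL$.
\item[(iii)] If $p_i(Z)\le6s$, then $I_i(Z)\in\cI$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we have
\[ |\cI|\le4^{6s}\prod_{a>s}\big(1+4^{-\omega(a)}\big)
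   \le4^{6s}\exp\Big(\sum_{j\ge1}2^{j-1}s\,4^{-j}\Big)=2^{12s}e^{s/2}\le2^{13s}. \]
Every $I\in\cI$ has at most $6s$ elements, so $A_{i,I}$ uses at most
$7sg\le14\kappa k/s$ colors. For (ii), every vertex $v$ satisfies
\[ \sum_ip_i(v)=\sum_{j=0}^{6s}|\{i:\chi_i(v)>2^jsg\}|
   \le\frac{2\kappa L}{sg}+14s\log n\le\frac{3sL}k . \]
For (iii), the assumption gives $p_i(z)=\omega(\psi_i(z))$ for all $z\in Z$. So the
total price of $I_i(Z)$ is at most $p_i(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Take $L=\lceil14k\log n\rceil$ rainbow decompositions from Theorems~\ref{thm:sep}
and~\ref{thm:rainbow}, with $\kappa=1000(55h)^2$. List the sets $A_{i,I}$ for all
$i\in[L]$ and $I\in\cI$, with repetitions. By Lemma~\ref{lem:price}(i), the $i$th
decomposition restricts to one of $G[A_{i,I}]$ of width $O(h^2k/s)$.

Let $|Z|\le k$. By parts (ii) and (iii), at least half of the indices $i$ have
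$I_i(Z)\in\cI$. So $Z$ lies in at least a $2^{-13s-1}$ fraction of the listed sets.

Finally, the number of members of $\cI$ with a prescribed number of blocks of each
price is a product of binomial coefficients. A dynamic program over the prices and
the remaining budget therefore samples from $\cI$ in time polynomial in $s$.
\end{proof}

\subsection{Lifting to apex-minor-free graphs for $d\ge1$}

We first show that separability passes to intersection graphs of small clusters. We
construct a metric in which the weight is spread out and then cut along a distance
function. This scheme is familiar from~\cite{BLR,FHL,Rab}.

\begin{lemma}\label{lem:cluster}
For all $h,r,\lambda$ there is $\alpha$ with the following property. Let $F$ be a
$K_h$-minor-free graph. Let $\cK$ be a family of vertex sets, each inducing a
connected subgraph of diameter at most $r$, such that every vertex lies in at most
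$\lambda$ of them. Then the intersection graph $\Gamma$ of $\cK$ is
$\alpha$-separable. Given $F$ and $\cK$, it has a polynomial-time separator routine.
\end{lemma}

\begin{proof}
Constants in this proof depend on $h,r,\lambda$. Subfamilies of $\cK$ satisfy the
same assumptions, so we need only separate $\Gamma$ itself. Let $\mu$ be weights of
total $1$ and let $c$ be costs on $\cK$. It suffices to delete a set of cost
$O(\|c\|)$ so that all components have weight at most $1-\eta$, for a constant
$\eta>0$. Repeating this on the heaviest component $O(1/\eta)$ times then gives a
balanced separator.

Choose a representative vertex in each $K\in\cK$ and move the weight of $K$ to it.
This defines weights $\nu$ of total $1$ on $F$.

\paragraph{A metric.}
Let $N=|V(F)|$ and $\alpha_0=55h$. Start with $x\equiv1$ on $V(F)$. For
$i=1,\dots,N$, find a separator $S_i$ of $F$ that is balanced for $\nu$ and has
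$x(S_i)\le\alpha_0\|x\|$, and increase $x$ by one on $S_i$. Each round increases
$\|x\|^2$ by at most $3\alpha_0\|x\|$, and hence $\|x\|$ by at most $3\alpha_0/2$. So
the final vector $\xi=x/N$ has $\|\xi\|\le2\alpha_0$. Each vertex $v$ lies in at most
$\xi(v)N$ of the sets $S_i$. Give each edge $uv$ the length $\xi(u)+\xi(v)$.

\begin{claim}\label{cl:spread}
If $|Y|\ge2$ and $\nu(Y)\ge3/4$, then $Y$ has two vertices at distance at least
$1/3$.
\end{claim}

\begin{proof}[Proof of the claim]
Choose $u,v\in Y$ independently, with probabilities proportional to $\nu$. For each
$i$, they lie in a common component of $F-S_i$ with probability at most $2/3$. So for
some $u,v\in Y$ this fails for at least $N/3$ indices. If $u\ne v$, every $u$--$v$
path meets all the corresponding sets $S_i$, and has length at least $1/3$. If $u=v$,
then $\xi(u)\ge1/3$, and $u$ is at distance at least $1/3$ from every other vertex.
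\end{proof}

\paragraph{Two distant sets.}
Apply Theorem~\ref{thm:agmw} to these lengths with radius $\delta=1/(4b)$. The sets
of the cover have diameter at most $1/4$. If one of them has weight at least $3/4$,
it is a single vertex by Claim~\ref{cl:spread}. Deleting the members of $\cK$ that
contain this vertex costs at most $\sqrt\lambda\|c\|$ and leaves weight at most
$1/4$. So assume that all sets of the cover have weight less than $3/4$.

Assign each vertex to one set $Y$ of the cover that contains its ball of radius
$\delta$, and let $Y^\circ$ consist of the vertices assigned to $Y$. Call $Y$
\emph{good} if $\nu(Y^\circ)\ge\nu(Y)/(2b)$. Since $\sum_Y\nu(Y)\le b$, the good sets
cover weight at least $1/2$. Select good sets one at a time until their union has
weight at least $1/8$. At that point its weight is less than $7/8$. Let $Q$ be the
complement of this union, and let $P$ be the union of the corresponding sets
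$Y^\circ$. Then $\nu(Q)\ge1/8$, $\nu(P)\ge1/(16b)$, and the distance between $P$ and
$Q$ exceeds $\delta$.

\paragraph{The cut.}
Let $f(v)$ be the minimum of $\delta$ and the distance from $v$ to $P$. For
$\theta\in[0,\delta)$, let
\[ \cK_\theta=\{K\in\cK:\textstyle\min_Kf\le\theta<\max_Kf\}. \]
Every other member of $\cK$ lies in $\{f\le\theta\}$ or in $\{f>\theta\}$. So each
component of $\Gamma-\cK_\theta$ has no representative in $Q$ or none in $P$, and its
weight is at most $1-1/(16b)$.

The function $f$ varies by at most $2r\max_K\xi$ on $K$, and
$\sum_K(\max_K\xi)^2\le\lambda\|\xi\|^2$. By the Cauchy--Schwarz inequality, the
average of $c(\cK_\theta)$ over $\theta$ is at most
$4r\sqrt\lambda\,\alpha_0\|c\|/\delta$. We take the cheapest $\cK_\theta$.
\end{proof}

The next lemma is a standard kind of consequence of Theorem~\ref{thm:fgt}.

\begin{lemma}\label{lem:expand}
Let $H$ be an apex graph and let $G$ be $H$-minor-free. Let $\cK$ be a family of
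vertex sets, each inducing a connected subgraph of diameter at most $R$, where
$R\geq1$. If the intersection graph of $\cK$ has a tree decomposition with bags of
size at most $t$, then $G^*=\bigcup_{K\in\cK}G[K]$ has treewidth $O_H(Rt)$.
\end{lemma}

\begin{proof}
Replace each bag by the union of its members. This is a tree decomposition of $G^*$,
because the members containing a given vertex form a clique in the intersection
graph. Suppose that a component of $G^*$ can be contracted to $Q_w$ with $w>2R+2$.
Then $Q_w$ has a tree decomposition in which every bag is a union of at most $t$
sets, each inducing a connected subgraph of diameter at most $R$.

Let $Q'$ be the subgrid obtained by removing $R+1$ rows or columns from each side. If
one of these sets meets $Q'$, it cannot reach the boundary of $Q_w$, so it meets at
most $2R+1$ rows and at most $2R+1$ columns. The unions of a row and a column of $Q'$
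are connected and pairwise intersect, so some bag meets all of them. That bag meets
every row or every column of $Q'$. Hence $w-2R-2\le t(2R+1)$, and
Theorem~\ref{thm:fgt} gives the bound.
\end{proof}

\begin{lemma}\label{lem:distcol}
Fix an apex graph $H$. Given an $H$-minor-free graph $G$ and $d,L\ge1$, one can
compute in polynomial time a $\kappa$-light list $\chi_1,\dots,\chi_L$ with
$\kappa=O_H(1)$, such that $\tw(G[N^d[\chi_i^{-1}(I)]])=O_H(d|I|)$ for every $i$ and
every set $I$ of colors.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:shortcut} with $\Delta=d+1$, and contract the parts to obtain
a minor $F$ of $G$. Apply Theorem~\ref{thm:agmw} to $F$ with unit lengths and the
radius $\rho$ from Theorem~\ref{thm:shortcut}. For $z\in V(G)$, choose a set $K(z)$
of the cover that contains the ball of radius $\rho$ around the part of $z$. Let
$\cK$ be the family of the distinct chosen sets, so $|\cK|\le n$.

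By Lemma~\ref{lem:cluster}, the intersection graph $\Gamma$ of $\cK$ is
$O_H(1)$-separable. Apply Theorem~\ref{thm:rainbow} to $\Gamma$, and let $\chi_i(z)$
be the color of $K(z)$ in the $i$th decomposition. This list is $O_H(1)$-light.

For $K\in\cK$, let $\widehat K\subseteq V(G)$ be the union of the parts in $K$. These
sets have intersection graph $\Gamma$, they induce connected subgraphs of diameter
$O_H(d)$, and $N^{d+1}[z]\subseteq\widehat{K(z)}$. Hence $G[N^d[\chi_i^{-1}(I)]]$ is
a subgraph of the union of the graphs $G[\widehat K]$ over the sets $K$ with color in
$I$. Lemma~\ref{lem:expand} applies to them with $t=|I|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Repeat the proof of Theorem~\ref{thm:cover} with the list from
Lemma~\ref{lem:distcol}. Each set $A_{i,I}$ uses $O_H(k/s)$ colors, so
$\tw(G[N^d[A_{i,I}]])=O_H(dk/s)$.
\end{proof}

\subsection{Counting}

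\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $s=\lceil\sqrt k\rceil$, and let $L=2^\ell$ be the least power of two that is at
least $14k\log n$. Take a $\kappa$-light list from Theorems~\ref{thm:sep}
and~\ref{thm:rainbow} if $d=0$, and from Lemma~\ref{lem:distcol} otherwise. We may
assume $\kappa\geq4$, so that Section~\ref{sec:price} applies. The sets $A_{i,I}$
have the required treewidth bound.

\paragraph{Assigning one index to each pattern.}
For $J\subseteq[L]$ put $P_J=\sum_{i\in J}p_i$. Given $Z$ with $|Z|\le k$, start with
the interval $J=[L]$ and repeatedly pass to the half with the smaller value of
$P_J(Z)$, choosing the left half in case of a tie. This ends at an index $i(Z)$. By
Lemma~\ref{lem:price}(ii) we have $p_{i(Z)}(Z)\le3s$, so $I_{i(Z)}(Z)\in\cI$.

Fix $i$, and let $[L]=J_0\supset J_1\supset\dots\supset J_\ell=\{i\}$ be the
successive halves that lead to $i$. The numbers $P_{J_0}(Z),\dots,P_{J_\ell}(Z)$
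determine whether $i(Z)=i$, and each is less than $B=3sL+1$. They are therefore the
base-$B$ digits of $w_i(Z)$, where $w_i=\sum_{j=0}^\ell B^jP_{J_j}$. So we can list a
set $T_i\subseteq\{0,\dots,B^{\ell+1}-1\}$ such that $i(Z)=i$ if and only if
$w_i(Z)\in T_i$. Here
\[ B^{\ell+1}=2^{O(\log^2k+(\log\log n)^2+1)}\le2^{O(\sqrt k)}n^{O(1)}. \]

\paragraph{Inclusion--exclusion over the blocks.}
For $I\in\cI$, let
$\varepsilon_I=\sum_{I'\in\cI,\,I'\supseteq I}(-1)^{|I'\setminus I|}$. The family
$\cI$ is closed under taking subsets, so every $Y\in\cI$ satisfies
\[ \sum_{I\in\cI,\,I\supseteq Y}\varepsilon_I
  =\sum_{I'\in\cI}\ \sum_{Y\subseteq I\subseteq I'}(-1)^{|I'\setminus I|}=1 . \]
Output the tuples $(A_{i,I},\varepsilon_I,w_i,T_i)$ for $i\in[L]$ and $I\in\cI$. For
a pattern $Z$, only those with $i=i(Z)$ and $I\supseteq I_i(Z)$ contribute, and their
coefficients sum to $1$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

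In each proof below we choose the pattern at random and bound the success probability
for every fixed output. By averaging, the same bound then holds for some fixed
pattern against any random output. We start with the known examples for separators in
graphs of bounded genus (cf.~\cite{GHT}).

\begin{lemma}\label{lem:example}
For $h\ge5$ and $N\ge h^2$, some $K_h$-minor-free graph with at most $N$ vertices has
treewidth $\Omega(h\sqrt N)$.
\end{lemma}

\begin{proof}
For bounded $h$, take a grid. Otherwise take a cubic expander on $m\le h^2$ vertices.
For an absolute $\epsilon>0$, deleting at most $\epsilon m$ of its vertices leaves a
component with more than $2m/3$ vertices. Let $p=\lfloor\sqrt{N/m}\rfloor$. Replace
each vertex by a $p\times p$ grid, and each edge by a matching that joins two sides
in order, using each side at most once. The resulting graph has Euler genus at most
$3m$. Since $K_h$ has Euler genus $\Omega(h^2)$, a suitable $m=\Theta(h^2)$ makes the
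graph $K_h$-minor-free.

Delete fewer than $\epsilon mp/4$ vertices. All but at most $\epsilon m$ grids keep
more than three quarters of their rows and of their columns intact. In each such grid
the intact rows and columns form a connected set, and for two adjacent grids these
sets are joined by a matching edge. So some component has more than half of all the
vertices. The treewidth is therefore $\Omega(mp)=\Omega(h\sqrt N)$.
\end{proof}

Taking $N=k\geq h^2$ and $Z=V(G)$ shows that $\Omega(h\sqrt k)$ pattern vertices in
some bag are unavoidable. Part (i) of the next theorem shows that constant
probability requires width $\Omega(h^2k)$, and it matches the trade-off in
Theorem~\ref{thm:cover}. Part (ii) matches Theorem~\ref{thm:dist}.

\begin{theorem}
\begin{enumerate}
\item[(i)] For $h\ge5$ and $t\ge h^2$, there is a $K_h$-minor-free graph $G$ such
that for every $k$ and every random set $A$ with $\tw(G[A])\le t$, some set $Z$ of
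size at most $k$ has $\Pr[Z\subseteq A]\le2^{-\Omega(h^2k/t)}$.
\item[(ii)] For $d\geq0$ and $t\ge\max(d,1)$, there is a planar graph $G$ such that
for every $k$ and every random set $A$ with $\tw(G[N^d[A]])\le t$, some set $Z$ of
size at most $k$ has $\Pr[Z\subseteq A]\le2^{-r}$, where
$r=\lfloor(d+1)k/(8t+8)\rfloor$. For $d=0$, the set $Z$ can be taken connected.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), Lemma~\ref{lem:example} gives a graph with $O(t^2/h^2)$ vertices and
treewidth at least $2t$. Every admissible set $A$ misses at least $t$ vertices, which
is an $\Omega(h^2/t)$ fraction. Let $Z$ consist of $k$ independent uniformly random
vertices.

For (ii), let $G$ be the grid of side $2t+2$. The union of $t+1$ rows and $t+1$
columns has treewidth at least $t+1$. So $N^d[A]$ contains at most $t$ whole rows or
at most $t$ whole columns. Choose $r$ rows and $r$ columns independently at random.
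Put at most $(4t+4)/(d+1)$ vertices of each into $Z$, so that $N^d[Z]$ contains them
all. Then $|Z|\le k$, and $Z\subseteq A$ has probability at most $2^{-r}$.
\end{proof}

Finally, small separators without costs are not enough. Let $G_{M,t}$ be the
Cartesian product of the star $K_{1,M}$ and the path on $t+1$ vertices. It consists
of a \emph{central path} and $M$ \emph{leaf paths}. Every $N$-vertex subgraph has
treewidth $O(\sqrt N)$. Indeed, after deleting the vertices whose position along the
path lies in the least populated residue class modulo $\lceil\sqrt N\rceil$, each
component has treewidth $O(\sqrt N)$.

\begin{theorem}
Let $r\geq1$. For every random induced subgraph of $G_{M,t}$ with a tree
decomposition of width at most $w$, there is a connected set $Z$ of size at most
$(r+1)(t+1)$ with the following property. The probability that $Z$ lies in the
subgraph and has at most $t$ vertices in each bag is at most $((w+1)/M)^r$.
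\end{theorem}

\begin{proof}
Let $Z$ consist of the central path and $r$ independent random leaf paths. Suppose
that the subgraph contains the central path and $w+2$ whole leaf paths. Then any two
central vertices are joined by $w+2$ internally disjoint paths, so they share a bag.
By the Helly property, one bag contains all $t+1$ of them. Hence success is possible
only if the subgraph contains at most $w+1$ whole leaf paths, and these must include
the $r$ chosen ones.
\end{proof}

Let $M$ tend to infinity, with $w$ bounded by a function of $k$. Then no success
probability of the form $1/(f(k)\,n^{O(1)})$ is possible with $t=o(k)$ pattern
vertices per bag.

\end{document}
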